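\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\B}{\mathcal B}
\newcommand{\W}{\mathcal W}
\newcommand{\m}{\mathfrak m}
\newcommand{\lsm}{\lesssim}
\newcommand{\vep}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\hgt}{ht}

\title{Discrete restriction beyond $L^6$ for arbitrary points on a circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

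\begin{document}
\begin{abstract}
We prove that there is an absolute exponent $q>6$ for which exponential sums with
frequencies in an arbitrary finite subset of a circle satisfy a uniform $L^q$ estimate.
In particular, any $N$ points on a circle have three-fold additive energy $O(N^3)$.
This removes both the logarithm and the rationality hypothesis from a theorem of Li and
Yung. The result holds for every conic other than a parabola, over every field of
characteristic zero. For parabolas over such fields we obtain the sharp bound
$O(N^3\log N)$. The proof combines a weak-type Schatten class estimate with an analysis of
extremal matrices at all places of a number field.
\end{abstract}
\maketitle

\section{Introduction}

For a finite subset $S$ of an abelian group, let
\[
 E_s(S)=\#\{(a_1,\dots,a_s,b_1,\dots,b_s)\in S^{2s}:a_1+\dots+a_s=b_1+\dots+b_s\}.
\]
Li and Yung \cite{LY} proved that $E_3(S)=O((\#S)^3\log(2+\#S))$ when $S$ consists of
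rational points of the parabola or the circle. Here we find the correct order for both
curves, with no assumption on the points.

By a \emph{conic} we mean an absolutely irreducible plane curve of degree two. It is a
\emph{parabola} if the quadratic part of its equation has rank one, and \emph{central}
otherwise. Circles, ellipses and hyperbolas are central.

\begin{theorem}\label{thm:energy}
Let $\mathcal C$ be a conic over a field of characteristic zero, and let
$S\subset\mathcal C$ be finite.
\begin{enumerate}[(a)]
\item If $\mathcal C$ is a parabola, then $E_3(S)\lsm(\#S)^3\log(2+\#S)$.
\item If $\mathcal C$ is central, then $E_3(S)\lsm(\#S)^3$. Moreover
$E_s(S)\lsm(\#S)^{2s-3-c}$ for all $s\ge4$, where $c>0$ is absolute.
\end{enumerate}
\end{theorem}

The notation $X\lsm Y$ means $X\le CY$ with $C$ absolute, unless a dependence is
indicated. Both bounds for $E_3$ are of optimal order. In (b) this is seen from the
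diagonal solutions, and in (a) from the points $(n,n^2)$, $1\le n\le N$; see
\cite{Bo,BlB}.

For the full set of lattice points on a circle, the bound $E_3(S)\lsm(\#S)^3$ was
suggested in \cite{KKW,BB}. It was proved by Xie and Zhang \cite{XZ}, together with a power
saving for $s\ge4$. Zhang and Zhang \cite{ZZ} then deduced uniform $L^q$ estimates for
lattice points on circles, for every $q<\infty$, from Vojta's height inequality. After
clearing denominators their theorem covers all sets of rational points. These arguments
rest on the arithmetic of the fixed field $\Q(i)$. For arbitrary real points on a circle,
the best bound we know of is $E_3(S)\lsm_\vep(\#S)^{3+\vep}$, proved by Cushman, Demeter
and Wu \cite{CDW} for all strictly convex curves. For the parabola, the rational case of
(a) is due independently to \cite{LY} and to Deng, Fan, Guo, Guo and Luo \cite{DFGGL}, and
Du \cite{Du1,Du2} has obtained sharp decoupling inequalities over $\R$. Part (a) allows
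complex points as well.

\subsection{Setup and statement of the main theorem}
Let $\Gamma$ be the group generated by $S$. It is free abelian of finite rank, so its dual
group $G$ is a torus. We write $G$ multiplicatively, denote its Haar probability measure by
$\mu$, and write $x(\xi)$ for the value of $x\in G$ at $\xi\in\Gamma$. Norms of functions
are taken on $G$ unless stated otherwise. Consider
\[
 F(x)=\sum_{a\in S}f_a\,x(a),\qquad f_a\in\C .
\]
The distribution of $F$ does not change if $\Gamma$ is enlarged. For $S\subset\R^2$, the
moments of $F$ are the mean values over $\R^2$ of the powers of
$|\sum_af_ae^{2\pi ia\cdot y}|$. For rational $S$ the sixth moment is the integral
estimated in \cite[Theorem 1.2]{LY}.

\begin{theorem}\label{thm:main}
There is an absolute exponent $q>6$ with the following property. Let $S$ be a finite subset
of a conic $\mathcal C$ over a field of characteristic zero. Then
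\begin{equation}\label{eq:weak}
 \norm F_{L^{6,\infty}}\lsm\Big(\sum_{a\in S}|f_a|^2\Big)^{1/2}.
\end{equation}
If $\mathcal C$ is central, then
\begin{equation}\label{eq:main}
 \norm F_{L^q}\lsm\Big(\sum_{a\in S}|f_a|^2\Big)^{1/2}.
\end{equation}
\end{theorem}

Since $\norm F_\infty\le(\#S)^{1/2}\norm F_2$, integrating \eqref{eq:weak} gives
$\norm F_6^6\lsm\log(2+\#S)\norm F_2^6$. Theorem~\ref{thm:energy} follows on taking all
$f_a=1$. For $s\ge4$ we may assume $q\le8$ and use $E_s(S)\le(\#S)^{2s-q}\norm F_q^q$.

A decoupling inequality such as \cite[Theorem 1.4]{LY} cannot give \eqref{eq:main} by
itself, since short arcs of a circle converge to a parabola after rescaling. We improve
the exponential sum estimate directly.

\subsection{Large exponents}
In view of \cite{ZZ} one might expect \eqref{eq:main} for every finite $q$. The number
fields used to disprove the unit distance conjecture show that this is false.

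\begin{proposition}\label{prop:large}
For all sufficiently large $s$, the ratio $E_s(S)/(\#S)^s$ is unbounded over finite subsets
$S$ of the real unit circle.
\end{proposition}

\begin{proof}
By \cite[Section 2]{ABG} there are an integer $D$ and CM fields of arbitrarily large degree
$2d$, each containing a set $S$ of $2^d$ elements with the following properties. All their
conjugates have modulus one, and $DS$ consists of algebraic integers. Under the Minkowski
embedding into $\C^d$, the $s$-fold sums from $S$ lie in the polydisc of radius $s$ and are
$1/D$-separated in the sup norm. There are therefore at most $(2sD+1)^{2d}$ of them. By
Cauchy--Schwarz, $E_s(S)/(\#S)^s\ge(2^s/(2sD+1)^2)^d$.
\end{proof}

Thus the critical exponent of the real circle is finite and strictly larger than $6$. We do
not determine it, and we make no attempt to give a numerical value for $q$.

\subsection{Sketch of proof}

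\subsubsection{A Schatten class estimate}
For a matrix $X$ indexed by $S\times S$, let $\norm X_p$ be its Schatten norm and
$\norm X$ its operator norm, and put
\[
 h_X(x)=\sum_{a\ne b}X(a,b)\,x(a-b).
\]
If $F=\sum_av_a\,x(a)$ has coefficients $v_a$ in a finite-dimensional Hilbert space, with
Gram matrix $\rho(a,b)=\langle v_a,v_b\rangle$, then
\[
 H_\rho:=|F|^2=\tr\rho+h_\rho .
\]
Every matrix $\rho\ge0$ arises in this way. In Sections
\ref{sec:geom}--\ref{sec:sum} we prove $\norm{h_X}_{L^{3,\infty}}\lsm\norm X_{16/15}$.
This contains \eqref{eq:weak}, and it has an additional gain when $X$ has many comparable
singular values.

\subsubsection{Extremal matrices}
Suppose that \eqref{eq:weak} is nearly attained at the level $|F|^2=A$. In
Section~\ref{sec:ext} we maximize, over matrices $\rho$, a functional adapted to this level.
The gain just mentioned forces the maximizer to have effective rank $A^{o(1)}$. It follows
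that we can pass to subsets of $S$ that are still nearly extremal, and which carry a
probability measure whose Fourier transform mostly has modulus close to $0$ or $1$. Here
``mostly'' refers to any measure on $G$ prescribed in advance.

\subsubsection{Heights}
In Section~\ref{sec:heights} the conic is $\{(z,1/z)\}$, the points lie in a number field,
and the prescribed measures are built from its absolute values. If the ratios $z/z'$ have
large height, we find two points that are congruent to great depth although their ratio has
much smaller height. If the ratios have bounded height, we find that most pairs of points
would have to be very close in most complex embeddings. Both conclusions contradict the
product formula.

\subsection{Comparison with earlier arguments}
Section~\ref{sec:broad} is a variant of the high-low method of Guth, Maldague and Wang
\cite{GMW}, in the lossless form found in \cite{LY,DFGGL}. We replace the pruning of
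wavepackets by a fixed partition of the frequencies. The summation in
Section~\ref{sec:sum} follows the treatment of $|F|^2$ in \cite{DFGGL}, with a bootstrap as
in \cite[Section 3]{XZ}. Strichartz estimates in Schatten classes go back to \cite{FLLS}.

The idea of passing to a number field and comparing all its absolute values is borrowed
from OpenAI's work on planar distances \cite{OAI1,OAI2}. Extremizers, random valuation
thresholds, and the selection of a height scale by a smallest ball also appear in
\cite[Section 3]{ZZ}, for even moments over $\Q(i)$. The last step in the case of large
height is a gap principle in the spirit of Mumford \cite{Mu}. No result of these papers is
used in the proof of Theorem~\ref{thm:main}.

\section{Geometry of conics}\label{sec:geom}

The field generated by the coordinates of $S$ and the coefficients of $\mathcal C$ embeds
in $\C$. Invertible affine maps preserve the distribution of $|F|$, and over $\C$ they
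carry $\mathcal C$ to $\{(z,z^2)\}$ or $\{(z,1/z)\}$. The second curve is the union of four
linear images of
\[
 \mathcal H=\{(z,1/z):z\ne0,\ 0\le\arg z<\pi/2\}.
\]
It therefore suffices to treat finite subsets of $\{(z,z^2)\}$ or of $\mathcal H$. We call
these sets \emph{normalized}, and write $z_a$ for the first coordinate of $a$.

A normalized set is a Sidon set: a nonzero difference $a-b$ determines $a$ and $b$. Indeed,
it determines $z_a-z_b$ and either $z_a+z_b$ or $z_az_b$. In the second case it determines
$\{z_a,-z_b\}$, and only $z_a$ lies in the quadrant. Consequently
\begin{equation}\label{eq:sidon}
 \norm{h_X}_{L^2}^2=\sum_{a\ne b}|X(a,b)|^2 .
\end{equation}

\begin{definition}
Sets $S_1,S_2\subset\C^2$ are \emph{transverse} if there are independent linear forms
$L_1,L_2$ with $|L_1|\le\frac12|L_2|$ on $S_1-S_1$ and $|L_2|\le\frac12|L_1|$ on $S_2-S_2$.
\end{definition}

For a half-open dyadic square $J\subset\C$, let $S_J=\{a\in S:z_a\in J\}$. Let $\W_n$
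consist of the pairs $(J,J')$ of squares of side $\ell=2^n$ such that $S_J$ and $S_{J'}$ are
nonempty, $\dist(J,J')\ge100\ell$, and the parents of $J$ and $J'$ are at distance less than
$200\ell$. As $n$ and $(J,J')$ vary, the sets $S_J\times S_{J'}$ partition the off-diagonal
part of $S\times S$. On $S_J\times S_{J'}$ we have $100\ell\le|z_a-z_b|\le206\ell$.

\begin{lemma}\label{lem:whitney}
Let $S$ be normalized and $(J,J')\in\W_n$.
\begin{enumerate}[(a)]
\item The sets $S_J$ and $S_{J'}$ are transverse.
\item There is a function $m_{JJ'}$ on $\C^2$, the Fourier transform of a measure of total
variation $O(1)$, that equals $1$ on $S_J-S_{J'}$ and is supported where $|\xi_1|\sim2^n$.
For fixed $n$ the supports of these functions have bounded overlap.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z_1,z_2$ be first coordinates of points of $S_J$ and $S_{J'}$ respectively.

For the parabola take $L_i(\xi)=\xi_2-2z_i\xi_1$. If $\xi=a-b$, then
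$L_i(\xi)=(z_a+z_b-2z_i)\xi_1$. This proves (a), and shows that $|L_1|\lsm\ell^2$ on
$S_J-S_{J'}$. Let $m_{JJ'}$ be a fixed smooth bump function of $(\xi_1/\ell,L_1/\ell^2)$,
supported away from $\xi_1=0$. On its support $\xi_2/\xi_1=2z_1+O(\ell)$, which gives
bounded overlap.

For $\mathcal H$ take $L_i(\xi)=\xi_1+z_i^2\xi_2$. If $\xi=a-b$, then
$L_i(\xi)=(z_i^2-z_az_b)\xi_2$. Put $M=\max(|z_1|,|z_2|)\ge50\ell$. Since $z_1,z_2$ lie in
one quadrant, $|z_1^2-z_2^2|\ge100\ell M$. On the other hand $|z_1^2-z_az_b|\le3\ell M$ for
$a,b\in S_J$, and likewise for $J'$. This proves (a).

Let $C$ be a large constant. Only $O(1)$ pairs in $\W_n$ have $|z_1|<C\ell$, and for these
we use a bump function of $\xi_1/\ell$ alone. For the other pairs,
$|L_1|\lsm\ell^2/|z_1|$ on $S_J-S_{J'}$, and we use a bump function of
$(\xi_1/\ell,|z_1|L_1/\ell^2)$. On its support $z_1^2\xi_2/\xi_1=-1+O(\ell/|z_1|)$. This
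determines $z_1$ in the quadrant up to $O(\ell)$.
\end{proof}

\section{The broad estimate}\label{sec:broad}

A family $\B$ of disjoint subsets of $\C^2=\R^4$ is \emph{separated} if
\[
 \dist(B,B')\ge\tfrac12\min(\diam B,\diam B')\qquad\text{for all distinct }B,B'\in\B.
\]

\begin{lemma}\label{lem:blocks}
Let a finite subset of $\R^4$ carry nonnegative weights with sum at most $w$, and let
$n\ge1$ be real. Then it has a partition into at most $2n$ blocks, each of which is a
singleton or has weight at most $16w/n$. The partition is a union of $81$ separated
families.
\end{lemma}

\begin{proof}
We may assume that $w>0$ and, after a translation, that the set lies in a dyadic cube
$Q_0$. Points of weight at least $w/n$ become singleton blocks, which may be put in any
family. For the other points, examine the dyadic subcubes $Q$ of $Q_0$ from small to large,
starting at a scale where no cube contains two points. Whenever the unassigned points of
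$Q$ have weight at least $w/n$, make them a block $B$ and set $Q_B=Q$. This block has
weight less than $16w/n$, because each child of $Q$ had unassigned weight less than $w/n$.
Any points left at the end form one more block, with cube $Q_0$. There are at most $n+1$
blocks.

For any dyadic cube $Q$, at most one block $B$ with $Q_B$ at least as large as $Q$ can meet
$Q$. Hence, given $B'$, at most $80$ other blocks $B$ with $Q_B$ at least as large as
$Q_{B'}$ meet $3Q_{B'}$. Color the blocks greedily with $81$ colors, in decreasing order of
the size of their cubes, so that these blocks receive colors different from that of $B'$.
Each color class is separated.
\end{proof}

\begin{proposition}[Broad estimate]\label{prop:broad}
There is an absolute constant $C_0$ with the following property. Let $S_1,S_2$ be
transverse subsets of a normalized set, and let $0<\tau\le1$. Let $F_i$ be a vector-valued
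sum with frequencies in $S_i$, whose Gram matrix has trace at most $1$ and norm at most
$\tau^2$. Then for $A\ge1$,
\[
 \mu\{\min(|F_1|^2,|F_2|^2)>C_0A\}\lsm\tau A^{-3}.
\]
\end{proposition}

\begin{proof}
Use the forms $L_1,L_2$ as coordinates on $\C^2$.

\emph{Step 1: square functions.} We claim that each $F_i$ is a sum of $O(1)$ functions of
the form $\sum_{B\in\B}F_B$. Here $\B$ is a separated family of subsets of $S_i$, the
frequencies of $F_B$ lie in $B$, and $g_\B=\sum_{B\in\B}|F_B|^2$ satisfies
\begin{equation}\label{eq:family}
 \int g_\B\le1,\qquad\Var(g_\B)\lsm\frac\tau A,\qquad
 \Big|\sum_{B\in\B'}F_B\Big|^2\le2Ag_\B\quad\text{for all }\B'\subset\B.
\end{equation}
Write $F_i=\sum v_ax(a)$ and apply Lemma~\ref{lem:blocks} with weights $|v_a|^2$, $w=1$ and
$n=A$. For each block let $\Sigma_B=\sum_{a\in B}v_av_a^*$, and let $\Pi_B$ be its spectral
projection for the interval $[\tau/A,\infty)$. The operator $\sum_B\Sigma_B$ has the same
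nonzero eigenvalues as the Gram matrix. Therefore
\begin{equation}\label{eq:proj}
 \sum_B\Pi_B\le\frac A\tau\sum_B\Sigma_B\le A\tau .
\end{equation}

First consider the functions $(1-\Pi_B)\sum_{a\in B}v_ax(a)$, grouped by color. Their Gram
matrices have norm at most $\tau/A$ and total trace at most $1$. So \eqref{eq:sidon} gives
the variance bound in \eqref{eq:family}, and Cauchy--Schwarz gives the last bound.

Next apply Lemma~\ref{lem:blocks} inside each block $B$, with $n=1/\tau$ and $w$ equal to
the weight of $B$. For each resulting sub-block $B'$ consider $\Pi_B\sum_{a\in B'}v_ax(a)$,
and group these functions by the colors of $B$ and $B'$. The families so obtained are
separated. A sub-block that is not a singleton has weight $O(\tau/A)$, so the variance
bound again follows from \eqref{eq:sidon}. If $u_B$ lies in the range of $\Pi_B$, then
\eqref{eq:proj} gives $|\sum u_B|^2\le A\tau\sum|u_B|^2$. Each $B$ has at most $2/\tau$
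sub-blocks, so the last bound in \eqref{eq:family} holds too. This proves the claim.

\emph{Step 2: stopping balls.} Let $g$ be the sum of all the $g_\B$ for $F_1$ and $F_2$, and
let $\bar g=\int g\lsm1$. We regard functions on $G$ as functions on $\R^4$, by sending $y$
to the character $\xi\mapsto e^{2\pi i\xi\cdot y}$. The averages of a continuous function on
$G$ over balls of $\R^4$ converge to its integral as the radius grows, uniformly in the
center.

Let $U\subset\R^4$ be the set where $\min(|F_1|^2,|F_2|^2)>C_0A$. If $C_0$ is large, then
$g>\bar g+1$ on $U$ by \eqref{eq:family}. For $y\in U$ take the largest ball centered at
$y$ on which the average of $g$ is at least $\bar g+1$. The radii of these balls are
bounded, say by $r_*$. By the Vitali lemma there are disjoint balls $D_j$ among them such
that the $5D_j$ cover $U\cap\{|y|\le R\}$ and
\begin{equation}\label{eq:vitali}
 \sum_j|D_j|\le\int_{|y|\le R+r_*}(g-\bar g)^2\,dy.
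\end{equation}

\emph{Step 3: bilinear restriction.} Fix $D_j$, with center $y_0$ and radius $r$. Let
$\eta(y)=\eta_0((y-y_0)/r)$, where $\eta_0$ is a fixed Schwartz function with
$|\eta_0|\ge1$ on $\{|y|\le5\}$ and Fourier support in $\{|\xi|\le1/4\}$. By the maximality
of $D_j$,
\[
 \int_{\R^4}g|\eta|^2\lsm r^4 .
\]
Write $F_i=F_i'+F_i''$, where $F_i'$ collects the $F_B$ with $\diam B\le1/r$. For those
$B$, Bernstein's inequality gives $\sup|F_B\eta|^2\lsm r^{-4}\int_{\R^4}|F_B\eta|^2$. The
last bound in \eqref{eq:family} holds, by the same proof, with $g_\B$ replaced by
$\sum_{B\in\B'}|F_B|^2$. Hence $|F_i'|^2\lsm A$ on $5D_j$.

The remaining blocks in a given family are more than $1/(2r)$ apart, so the corresponding
functions $F_B\eta$ are orthogonal. Hence $\int_{\R^4}|F_i''\eta|^2\lsm r^4$. The Fourier
transform of $F_i''\eta$ is supported in the $1/r$-neighborhood $N_i$ of $S_i$. By
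transversality, every set $N_1\cap(\xi-N_2)$ has diameter $O(1/r)$. Plancherel and
Cauchy--Schwarz, applied to each pair of scalar components, now give
\[
 \int_{\R^4}|F_1''\eta|^2|F_2''\eta|^2
 \lsm r^{-4}\int_{\R^4}|F_1''\eta|^2\int_{\R^4}|F_2''\eta|^2\lsm r^4 .
\]
If $C_0$ is large, then $|F_1''||F_2''|\ge A$ on $U\cap5D_j$. Thus
$|U\cap5D_j|\lsm A^{-2}|D_j|$. By \eqref{eq:vitali}, the upper density of $U$ is
$O(A^{-2}\Var g)=O(\tau A^{-3})$. The corresponding subset of $G$ is open, so its measure
obeys the same bound.
\end{proof}

\section{Summation over scales}\label{sec:sum}

\begin{theorem}\label{thm:schatten}
If $S$ is normalized, then $\norm{h_X}_{L^{3,\infty}}\lsm\norm X_{16/15}$ for every matrix
$X$.
\end{theorem}

Fix $S$. Let $L$ be the least constant such that $\norm{H_\rho}_{L^{3,\infty}}\le L\tr\rho$
for all $\rho\ge0$, so that $1\le L\le\#S$. We will prove
\begin{equation}\label{eq:boot}
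 \norm{h_X}_{L^{3,\infty}}\lsm L^{1/2}\norm X_{16/15}.
\end{equation}
Taking $X=\rho$ gives $L\lsm1+L^{1/2}$, so $L\lsm1$. This proves both
Theorem~\ref{thm:schatten} and \eqref{eq:weak}. Let $X_{JJ'}$ be the restriction of $X$ to
$S_J\times S_{J'}$, and put $h_{JJ'}=h_{X_{JJ'}}$. Inequality \eqref{eq:boot} is the
combination of the next three lemmas.

\begin{lemma}
For $(J,J')\in\W_n$ we have
$\norm{h_{JJ'}}_{L^{3,\infty}}\lsm L^{1/2}\norm{X_{JJ'}}_{16/15}$.
\end{lemma}

\begin{proof}
First let $Y$ be supported on $S_J\times S_{J'}$, with rank at most $R$ and
$\norm Y\le1/R$. The singular value decomposition gives $h_Y=\langle F_1,F_2\rangle$, where
$F_1,F_2$ are as in Proposition~\ref{prop:broad} with $\tau=R^{-1/2}$. Put
$H=|F_1|^2+|F_2|^2$ and $m=\min(|F_1|^2,|F_2|^2)$, so that $|h_Y|^2\le Hm$.

Proposition~\ref{prop:broad} gives $\norm{m1_{m>C_0}}_{L^{3,\infty}}\lsm R^{-1/6}$. Hence
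$\norm{h_Y1_{m>C_0}}_{L^{3,\infty}}\lsm L^{1/2}R^{-1/12}$. On the complementary set,
\eqref{eq:sidon} gives
\[
 \int_{m\le C_0}|h_Y|^3\lsm\norm{h_Y}_{L^2}\norm H_{L^2}\lsm R^{-1/2}.
\]
Therefore $\norm{h_Y}_{L^{3,\infty}}\lsm L^{1/2}R^{-1/12}$.

Now group the singular values $s_1\ge s_2\ge\cdots$ of $X_{JJ'}$ into the ranges
$R\le j<2R$, with $R$ dyadic. Such a range contributes
\[
 O(L^{1/2}R^{11/12}s_R)=O(L^{1/2}R^{-1/48}\norm{X_{JJ'}}_{16/15}).
\]
We may sum over $R$ because $L^{3,\infty}$ has an equivalent norm.
\end{proof}

\begin{lemma}
We have
\[
 \norm{h_X}_{L^{3,\infty}}^2\lsm
 \sum_n\Big(\sum_{(J,J')\in\W_n}\norm{h_{JJ'}}_{L^{3,\infty}}^{4/3}\Big)^{3/2}.
\]
\end{lemma}

\begin{proof}
For functions $u_{JJ'}$ on $G$, put $\mathcal T_nu=\sum_{\W_n}m_{JJ'}(D)u_{JJ'}$, with the
Fourier multipliers of Lemma~\ref{lem:whitney}. The operator $\mathcal T_n$ maps
$\ell^2(L^2)$ to $L^2$ and $\ell^1(L^\infty)$ to $L^\infty$, with norms $O(1)$. Hence it
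maps $\ell^{4/3}(L^p)$ to $L^p$ for $p=2$ and $p=4$. The frequencies of $\mathcal T_nu$
satisfy $|\xi_1|\sim2^n$. The Littlewood--Paley inequality on $\R^2$, transferred to $G$,
therefore gives
\begin{equation}\label{eq:LP}
 \Big\|\sum_n\mathcal T_nu\Big\|_{L^p}^2\lsm
 \sum_n\Big(\sum_{\W_n}\norm{u_{JJ'}}_{L^p}^{4/3}\Big)^{3/2},\qquad p=2,4.
\end{equation}
Recall that $L^{3,\infty}=(L^2,L^4)_{2/3,\infty}$; see \cite{BL}. Given $t>0$, we can thus
write each $u_{JJ'}$ as $u'+u''$ with
$\norm{u'}_{L^2}+t\norm{u''}_{L^4}\lsm t^{2/3}\norm{u_{JJ'}}_{L^{3,\infty}}$. Applying
\eqref{eq:LP} to the two parts, for every $t$, shows that \eqref{eq:LP} also holds with
$L^{3,\infty}$ in place of $L^p$. Now take $u_{JJ'}=h_{JJ'}$.
\end{proof}

\begin{lemma}
We have
$\sum_n\big(\sum_{\W_n}\norm{X_{JJ'}}_{16/15}^{4/3}\big)^{3/2}\lsm\norm X_{16/15}^2$.
\end{lemma}

\begin{proof}
Clearly $\sum_n\sum_{\W_n}\norm{X_{JJ'}}_2^2\le\norm X_2^2$. We claim that also
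\begin{equation}\label{eq:trace}
 \sum_n\Big(\sum_{\W_n}\norm{X_{JJ'}}_1^{6/5}\Big)^{5/3}\lsm\norm X_1^2 .
\end{equation}
Complex interpolation then gives the lemma, with the smaller inner exponent $24/19$ in
place of $4/3$.

By the triangle inequality, it suffices to prove \eqref{eq:trace} for
$X(a,b)=f_a\overline{f'_b}$ with $f,f'$ unit vectors. Let $\pi$ be the probability measure
on $\C$ with mass $(|f_a|^2+|f'_a|^2)/2$ at $z_a$. Then
$\norm{X_{JJ'}}_1^2\le4\pi(J)\pi(J')$. Since $\sum_{\W_n}\pi(500J)\lsm1$, H\"older's
inequality gives
\[
 \Big(\sum_{\W_n}(\pi(J)\pi(J'))^{3/5}\Big)^{5/3}
 \lsm\sum_{\W_n}\frac{\pi(J)\pi(J')}{\pi(500J)^{2/3}}.
\]
For $z\in J$ and $z'\in J'$, the square $500J$ contains the closed disc $D(z,|z-z'|)$. So
the sum over $n$ of the right side is at most
\[
 \iint\pi\big(D(z,|z-z'|)\big)^{-2/3}\,d\pi(z')\,d\pi(z)\le\int_0^1t^{-2/3}\,dt=3.\qedhere
\]
\end{proof}

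For a bounded function $V$ on $G$, let $T_V(a,b)=\int V(x)\,x(b-a)\,d\mu(x)$. Then
$\tr(T_V\rho)=\int VH_\rho$, and $T_V\ge0$ if $V\ge0$. The dual form of
Theorem~\ref{thm:schatten} is
\begin{equation}\label{eq:dual}
 \Big\|T_V-\Big(\int V\Big)\mathrm{Id}\Big\|_{16}\lsm\norm V_{L^{3/2,1}}.
\end{equation}

\section{Extremal matrices}\label{sec:ext}

\subsection{Rich sets}
It remains to prove \eqref{eq:main} for $S\subset\mathcal H$. Let $A$ be large, and put
$\vep=1/32$ and $\theta=A^{-1/8}$. Define convex functions on $[0,\infty)$ by
\[
 \Phi(0)=0,\qquad\Phi'(t)=\min(t^3/A,\,At),\qquad\psi(t)=t^{1+\vep}+\theta t .
\]
For $0\le s\le1$ we have
\begin{equation}\label{eq:doubling}
 s^3\Phi'(t)\le\Phi'(st)\le s\Phi'(t),\quad s^4\Phi(t)\le\Phi(st)\le s^2\Phi(t),\quad
 2\Phi(t)\le t\Phi'(t)\le4\Phi(t).
\end{equation}
Call $\rho\ge0$ \emph{admissible} if $\tr\psi(\rho)\le1$, and set
\[
 \Lambda(S)=\max\Big\{\int\Phi(H_\rho):\rho\text{ admissible and indexed by }S\times S\Big\}.
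\]
An admissible $\rho$ satisfies $\norm\rho_{16/15}\le1$ and $\tr\rho\le A^{1/8}$. It also
satisfies $H_\rho\le\#S$, so
\begin{equation}\label{eq:small}
 \Lambda(S)\le(\#S)^4/A .
\end{equation}

\begin{proposition}\label{prop:gain}
There is $c>0$ such that $\Lambda(S)\le A^{-c}$ for all sufficiently large $A$ and all
finite $S\subset\mathcal H$.
\end{proposition}

This implies \eqref{eq:main}. Indeed, if $\sum|f_a|^2=1/2$, then the Gram matrix of $F$ is
admissible. Since $\Phi(A)=A^3/4$, we get $\mu\{|F|^2>A\}\le4A^{-3-c}$, and any
$q<6+2c$ will do.

Suppose that Proposition~\ref{prop:gain} is false. Then there is a sequence of pairs
$(A,S)$ with $A\to\infty$ and $\Lambda(S)\ge A^{-o(1)}$. From now on all objects depend on
the position in this sequence, while implicit constants do not. We pass to subsequences
freely. A subset $B\subset S$ is \emph{rich} if $\Lambda(B)\ge A^{-o(1)}$. By
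\eqref{eq:small}, the cardinality of a rich set tends to infinity.

\subsection{The maximizer and its coupling}\label{sec:max}
In this subsection and the next, $S$ may be any rich set. Let $\rho$ attain
$\Lambda=\Lambda(S)$, and let $F=\sum v_ax(a)$ have Gram matrix $\rho$. Put
\[
 V=\Phi'(|F|^2),\qquad T=T_V,\qquad Z=\tr(T\rho)=\int V|F|^2\sim\Lambda .
\]
By the convexity of $\Phi$, the matrix $\rho$ also maximizes $\tr(T\rho')$ over admissible
$\rho'$. Since $0\ne T\ge0$, we have $\tr\psi(\rho)=1$, and there is a Lagrange multiplier
$\lambda>0$ such that $\rho$ maximizes $\tr(T\rho')-\lambda\tr\psi(\rho')$ over all
$\rho'\ge0$. This strictly concave problem has the unique solution given by
\begin{equation}\label{eq:EL}
 (1+\vep)\lambda\rho^\vep=(T-\lambda\theta)_+ .
\end{equation}
In particular $T\le\lambda\psi'(\rho)$ and $T\rho=\lambda\rho\psi'(\rho)$. Hence
$\lambda\le Z\le2\lambda$, and the matrix $\omega=T\rho/Z$ is a function of $\rho$ with
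\begin{equation}\label{eq:omega}
 \tr\omega=1,\qquad\tfrac12\psi(\rho)\le\omega\le4\rho .
\end{equation}

\begin{lemma}\label{lem:rank}
We have $\tr\rho^{1/2}\le A^{o(1)}$.
\end{lemma}

\begin{proof}
Theorem~\ref{thm:schatten} gives $\mu\{|F|^2>t\}\lsm t^{-3}$ for $t\ge t_0:=2A^{1/8}$.
Therefore
\[
 \norm V_{L^{3/2,1}}\lsm\Phi'(t_0)+\int_{t_0}^\infty\frac{\Phi''(t)}{t^2}\,dt\lsm1,\qquad
 \int V\lsm\Phi'(t_0)+\int_{t_0}^\infty\frac{\Phi''(t)}{t^3}\,dt\lsm A^{-5/8}.
\]
Since $\lambda\ge A^{-o(1)}$, we eventually have $\lambda\theta\ge\int V$. Then
\eqref{eq:EL} and \eqref{eq:dual} give
$\tr\rho^{1/2}=\norm{\rho^\vep}_{16}^{16}\lsm\lambda^{-16}$.
\end{proof}

Define
\[
 K(a,b)=|\omega^{1/2}(a,b)|^2,\qquad\nu(a)=\omega(a,a).
\]
Then $K$ is a symmetric probability measure on $S\times S$, with both marginals equal to
$\nu$. We call $\nu$ the \emph{extremal measure} of $S$.

\begin{lemma}\label{lem:rich}
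\begin{enumerate}[(a)]
\item For $B\subset S$ we have $\Lambda(B)\gtrsim\nu(B)^8\Lambda$. In particular $B$ is rich
if $\nu(B)\ge A^{-o(1)}$, and $\max_a\nu(a)=o(1)$.
\item If $\mathcal G\subset S\times S$ and $K(\mathcal G)\gtrsim1$, then for some $b\in S$
the set $\mathcal G_b=\{a:(a,b)\in\mathcal G\}$ is rich.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $F_B=\sum_{a\in B}v_ax(a)$ and $\beta=\nu(B)>0$. The Gram matrix of $F_B$ is a
compression of $\rho$, so it is admissible. We have $\beta Z=\int V\langle F,F_B\rangle$, and
hence $\int V|F_B|^2\ge\beta^2Z$ by Cauchy--Schwarz. The set where
$|F_B|^2\le\beta^2|F|^2/2$ contributes at most $\beta^2Z/2$ to this integral. Elsewhere
$V\lsm\beta^{-6}\Phi'(|F_B|^2)$ by \eqref{eq:doubling}. Thus
$\int\Phi(|F_B|^2)\gtrsim\beta^8Z$. The assertion about atoms follows from \eqref{eq:small}.

(b) Let $\gamma(a)=\omega^{1/2}(a,a)$ and $\delta=K(\mathcal G)$. We have
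$K(a,b)\le\gamma(a)\gamma(b)$, and $M:=\sum_a\gamma(a)\le A^{o(1)}$ by \eqref{eq:omega} and
Lemma~\ref{lem:rank}. The points $a$ with $\nu(a)\le\delta\gamma(a)/(2M)$ have total
$\nu$-measure at most $\delta/2$. Discarding them, we find
\[
 \frac\delta2\le\frac{2M}\delta\sum_b\gamma(b)\,\nu(\mathcal G_b).
\]
So $\nu(\mathcal G_b)\ge\delta^2/(4M^2)$ for some $b$, and (a) applies.
\end{proof}

\subsection{Two correlation inequalities}
For a function $\varphi$ on $S$, also regarded as a diagonal matrix, put
\[
 F_\varphi=\sum_a\varphi(a)v_a\,x(a),\qquad
 K[\varphi]=\sum_{a,b}K(a,b)\varphi(a)\overline{\varphi(b)}
 =\tr(\omega^{1/2}\varphi\,\omega^{1/2}\varphi^*)\ge0 .
\]
Let $\kappa=2\vep/(1+\vep)$. We claim that, uniformly for $|\varphi|\le2$,
\begin{equation}\label{eq:transfer}
 Z^{-1}\int V|F_\varphi|^2\lsm K[\varphi]^\kappa+o(1).
\end{equation}
Let $r_i$ be the eigenvalues of $\rho$, and let $\varphi_{ij}$ be the entries of $\varphi$
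in an eigenbasis. Since $T\le\lambda\psi'(\rho)$, the left side of \eqref{eq:transfer} is
\[
 Z^{-1}\tr(T\varphi\rho\varphi^*)\le2\sum_{i,j}r_i^\vep r_j|\varphi_{ij}|^2+4\theta\tr\rho .
\]
The last term is $o(1)$ by Lemma~\ref{lem:rank}. Next,
$r_i^\vep r_j=(r_j^{1+\vep})^{1-\kappa}\big((r_ir_j)^{(1+\vep)/2}\big)^\kappa$ and
$\rho^{1+\vep}\le2\omega$. So H\"older's inequality bounds the double sum by
$4^{1-\kappa}(2K[\varphi])^\kappa$. This proves \eqref{eq:transfer}.

For $\chi\in G$ write $\hat\nu(\chi)=\sum_a\nu(a)\chi(a)$. Also put $P(u)=\Phi'(u^2)$, so
that $V=P(|F|)$.

\begin{lemma}\label{lem:corr}
Uniformly for $\chi\in G$, the number $m=|\hat\nu(\chi)|$ satisfies
\[
 m^6(1-m)^2\lsm K[\chi-\hat\nu(\chi)]^\kappa+o(1).
\]
\end{lemma}

\begin{proof}
Let $\varphi=\chi-\hat\nu(\chi)$, $u=|F(x)|$ and $u'=|F(x\chi)|$. Then
$|F_\varphi(x)|\ge|u'-mu|$ and $|F_{\bar\varphi}(x\chi)|\ge|u-mu'|$. Hence
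\[
 \int V|F_\varphi|^2+\int V|F_{\bar\varphi}|^2\ge
 \int\big(P(u)(u'-mu)^2+P(u')(u-mu')^2\big).
\]
We check that the last integrand is at least $2^{-6}m^6(1-m)^2P(U)U^2$, where
$U=\max(u,u')$. By symmetry assume $u\ge u'$. If $u'\le mu/2$, the first term is at least
$m^2P(u)u^2/4$. Otherwise $P(u')\ge(m/2)^6P(u)$ and $u-mu'\ge(1-m)u$, so the second term
suffices. Since $\int P(U)U^2\ge Z$ and $K[\bar\varphi]=K[\varphi]$, the lemma follows from
\eqref{eq:transfer}.
\end{proof}

\begin{lemma}\label{lem:coinc}
Fix $\delta>0$. Let $k:\Gamma\to[0,1]$ be positive definite, with $k(0)=1$ and
$\delta\le\int k\,d\nu\le1-\delta$. If $A$ is large enough, independently of $k$, then
\[
 \sum_{a,b}K(a,b)\,k(a-b)\,(1-k(b))\gtrsim_\delta1 .
\]
\end{lemma}

\begin{proof}
Write $F=F'+F''$ with $F'=F_k$ and $F''=F_{1-k}$. We estimate
$I=\int P(|F'|)|F''|^2$ from below and from above.

Put $t=\tr(k\psi(\rho))$, which lies in $[\delta/2,1-\delta/2]$ by \eqref{eq:omega}. Since
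$\psi$ is convex and $\psi(0)=0$, Jensen's inequality in an eigenbasis of $k\rho k$ gives
$\tr\psi(k\rho k)\le\tr(k\psi(\rho)k)\le t$. Therefore $t^{-1/(1+\vep)}k\rho k$ is
admissible. The same argument applies to $1-k$. By \eqref{eq:doubling} and the definition of
$\Lambda$,
\[
 \int\Phi(|F'|^2)+\int\Phi(|F''|^2)\le
 \big(t^{2/(1+\vep)}+(1-t)^{2/(1+\vep)}\big)\Lambda\le(1-c_\delta)\Lambda .
\]
For $0<s<1$ we have pointwise
\[
 \Phi(|F|^2)\le(1+s)^8\big(\Phi(|F'|^2)+\Phi(|F''|^2)\big)+C_sP(|F'|)|F''|^2 .
\]
Here the first term suffices if one of $|F'|,|F''|$ is at most $s$ times the other, and the
second term suffices otherwise. Integrating, with $s$ small in terms of $\delta$, gives
$I\gtrsim_\delta Z$.

By Bochner's theorem, $k(\xi)=\int\chi(\xi)\,d\m(\chi)$ for a probability measure $\m$ on
$G$. Thus $F'(x)=\int F(x\chi)\,d\m(\chi)$. The function $P$ is comparable to the increasing
convex function $\int_0^uP(s)\,ds/s$, so $P(|F'(x)|)\lsm\int V(x\chi)\,d\m(\chi)$. By a
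change of variables, \eqref{eq:transfer} and Jensen's inequality,
\[
 \frac IZ\lsm\frac1Z\iint V|F_{\bar\chi(1-k)}|^2\,d\mu\,d\m(\chi)
 \lsm\Big(\sum_{a,b}K(a,b)k(a-b)(1-k(a))(1-k(b))\Big)^\kappa+o(1).
\]
Comparing the two bounds proves the lemma.
\end{proof}

\subsection{Passing to a stable subset}

\begin{proposition}\label{prop:stable}
Let $S'$ be rich, let $\m$ be a probability measure on $G$, and fix $\delta>0$. Then $S'$
has a rich subset whose extremal measure $\nu$ satisfies
\begin{equation}\label{eq:stable}
 \int|\hat\nu|\,(1-|\hat\nu|)\,d\m\le\delta .
\end{equation}
\end{proposition}

\begin{proof}
Let $e_a\in L^2(\m)$ be the unit vector $\chi\mapsto\chi(a)$. Suppose that $B\subset S'$ is
rich, that $\norm{e_a-o}\le r\le1$ for all $a\in B$ and some $o\in L^2(\m)$, and that
\eqref{eq:stable} fails for $B$. We find a rich subset of $B$ for which $r^2$ can be
decreased by a positive amount depending only on $\delta$. Starting from $B=S'$ and $r=1$,
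this can happen only $O_\delta(1)$ times, which proves the proposition.

Let $K,\nu$ belong to $B$, and put $\bar e=\sum\nu(a)e_a$. By Lemma~\ref{lem:corr} and
Jensen's inequality, there is $\eta=\eta(\delta)>0$ such that
\begin{equation}\label{eq:cov}
 \sum_{a,b}K(a,b)\operatorname{Re}\langle e_a-\bar e,e_b-\bar e\rangle
 =\int K[\chi-\hat\nu(\chi)]\,d\m(\chi)\ge\eta .
\end{equation}
If $\norm{\bar e-o}\ge\eta/8$, then $\sum\nu(a)\norm{e_a-\bar e}^2\le r^2-\eta^2/64$. The set
where $\norm{e_a-\bar e}^2\le r^2-\eta^2/128$ then has $\nu$-measure at least $\eta^2/128$,
and it is rich by Lemma~\ref{lem:rich}(a).

Suppose instead that $\norm{\bar e-o}<\eta/8$. The real parts in \eqref{eq:cov} are at most
$4$, so they exceed $\eta/2$ with $K$-probability at least $\eta/8$. By
Lemma~\ref{lem:rich}(b), there are a vector $v=e_b-\bar e$ and a rich set of points $a$ with
$\operatorname{Re}\langle e_a-\bar e,v\rangle\ge\eta/2$. As $\norm v\le2$, these points
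satisfy $\operatorname{Re}\langle e_a-o,v\rangle\ge\eta/4$. Hence
$\norm{e_a-o-\eta v/16}^2\le r^2-\eta^2/64$.
\end{proof}

\section{Heights}\label{sec:heights}

\subsection{Reduction to a number field}
Return to the original rich set $S\subset\mathcal H$. Let $\mathcal V$ be the $\Q$-span of
the numbers $z_a^{\pm1}$, and let $\mathcal R$ be the $\Q$-algebra that they generate. We
claim that some homomorphism $\mathcal R\to\overline\Q$ is injective on $\mathcal V$.

By Noether normalization, $\mathcal R$ is finite over a polynomial ring
$\Q[t_1,\dots,t_d]$. A nonzero $f\in\mathcal V$ divides, in $\mathcal R$, its norm to
$\Q(t_1,\dots,t_d)$, and this norm is a nonzero polynomial. The norm is a polynomial map on
the finite-dimensional space $\mathcal V$, so these polynomials have degree bounded by some
$D$. Choose algebraic values of the $t_i$ at which no nonzero rational polynomial of degree
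at most $D$ vanishes. Extending this evaluation to $\mathcal R$ proves the claim.

Applying the homomorphism to both coordinates embeds $\Gamma$ in $\mathbb K^2$, for a number
field $\mathbb K$, and each $a\in S$ still has the form $(z_a,1/z_a)$. Everything in
Section~\ref{sec:ext} depends only on the pair $(\Gamma,S)$, so we now regard $\Gamma$ as a
subgroup of $\mathbb K^2$.

For a place $v$ of $\mathbb K$, let $|\cdot|_v$ extend the usual absolute value of $\Q_v$,
and put $n_v=[\mathbb K_v:\Q_v]/[\mathbb K:\Q]$. The archimedean weights $n_v$ have sum
$1$. The height $\hgt(z)=\sum_vn_v\log^+|z|_v$ satisfies
\[
 \hgt(1/z)=\hgt(z)\quad(z\ne0),\qquad\hgt(z\pm z')\le\hgt(z)+\hgt(z')+\log2 .
\]
The first of these is the product formula.

\subsection{Thresholds}
Let $\Omega$ be the set of pairs $w=(v,r)$ with $\min_S|z_a|_v\le r<\max_S|z_a|_v$, equipped
with the finite measure $dw=n_v\,dr/r$. For $a,b\in S$ put
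\[
 u_a(w)=1_{\{|z_a|_v>r\}},\qquad
 d(a,b)=\norm{u_a-u_b}_{L^2(\Omega)}^2=2\hgt(z_a/z_b).
\]
Then $d$ is a pseudometric on $S$, and diameters below refer to it.

An \emph{orientation} is a measurable function $o:\Omega\to\{0,1\}$. Given an orientation,
define for $\xi\in\Gamma$
\[
 |\xi|_w=\begin{cases}|\xi_1|_v/r,&o(w)=0,\\ r|\xi_2|_v,&o(w)=1,\end{cases}
 \qquad
 k_w(\xi)=\begin{cases}1_{\{|\xi|_w\le1\}},&v\text{ finite},\\
 \exp(-|\xi|_w^2),&v\text{ archimedean}.\end{cases}
\]
Each $k_w$ is positive definite. For $a\in S$, the function $p_a=|u_a-o|$ is almost
everywhere the indicator of $\{|a|_w>1\}$. This is where we use that the two coordinates
of $a$ are reciprocal. Call a function on $\Omega$ \emph{negligible} if its $L^1$ norm is
bounded by an absolute constant.

\begin{lemma}\label{lem:local}
Let $a,a',b\in S$ with $a\ne a'$. Up to negligible errors:
\begin{enumerate}[(a)]
\item $k_w(a)=1-p_a(w)$;
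\item $k_w(a\pm b)=1$ where $p_a=p_b=0$, and $k_w(a\pm b)=0$ where $p_a\ne p_b$;
\item $k_w(a+b)+k_w(a-b)\le1$ where $p_a=p_b=1$.
\end{enumerate}
Moreover,
\begin{equation}\label{eq:gap}
 \int k_w(a-b)\,k_w(a'-b)\,(1-k_w(b))\,dw\le d(a,a')+O(1).
\end{equation}
\end{lemma}

\begin{proof}
At finite places (a) and (b) are exact. There (c) can fail only when
$|2a|_w\le1<|a|_w$, which happens on a set of measure at most $2\log2$.

On the archimedean part of $\Omega$, the function $\epsilon_\xi=\min(|\xi|_w,|\xi|_w^{-1})$
is negligible for every $\xi$. By the triangle inequality, the errors in (a) and (b) are
$O(\epsilon_a+\epsilon_b)$. The error in (c) is $O(\epsilon_a)$, because one of
$|a\pm b|_w$ is at least $|a|_w$.

By (a) and (b), we may restrict the integral in \eqref{eq:gap} to the set where $p_a=1$.
Also
\[
 k_w(a-b)k_w(a'-b)\le1_{\{|a-a'|_w\le1\}},
\]
with an error $O(\epsilon_{a-a'})$ at archimedean places. Write $z=z_a$ and $z'=z_{a'}$.
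Allowing for both values of $o$, the set $\{|a-a'|_w\le1<|a|_w\}$ has measure at most
\[
 \hgt\Big(\frac z{z-z'}\Big)+\hgt\Big(\frac{z'}{z-z'}\Big)
 =\hgt\Big(1-\frac{z'}z\Big)+\hgt\Big(1-\frac z{z'}\Big)\le d(a,a')+2\log2.\qedhere
\]
\end{proof}

Put $N(\xi)=\int(1-k_w(\xi))\,dw$. Let $W$ be a Poisson process on $\Omega$ with intensity
$t\,dw$, and let $k_W=\prod_{w\in W}k_w$. This function is positive definite, and the
Laplace functional of the process gives
\begin{equation}\label{eq:poisson}
 \E\,k_W(\xi)=e^{-tN(\xi)},\qquad
 \E\,k_W(\xi)(1-k_W(b))=e^{-tN(\xi)}\Big(1-e^{-t\int k_w(\xi)(1-k_w(b))\,dw}\Big).
\end{equation}
In particular $e^{-tN}$ is positive definite.

\subsection{Shrinking the diameter}

\begin{proposition}\label{prop:shrink}
Suppose that a rich set has diameter $O(R)$, where $R\to\infty$. Then for every fixed
$\delta>0$ it has a rich subset of diameter at most $\delta R$.
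\end{proposition}

\begin{proof}
Suppose that $\norm{u_a-\bar u}^2\le R$ on a rich set, for some real
$\bar u\in L^2(\Omega)$. We show that a rich subset satisfies the same condition with
$0.995R$ in place of $R$ and with a new center. A bounded number of repetitions then proves
the proposition.

Use the orientation $o=1_{\{\bar u>1/2\}}$. Then $\int p_a\le4R$ on our set, so $N(a)$ and
$N(a\pm b)$ are $O(R)$ by Lemma~\ref{lem:local}. Let $s>0$ be a small constant, and let $\m$
be the probability measure on $G$ with Fourier transform $k=e^{-sN/R}$. Pass to a rich
subset for which \eqref{eq:stable} holds with $s^2$ on the right. Let $a,b$ be independent
points drawn from its extremal measure $\nu$.

For $|\zeta|\le1$ we have
$|\zeta|\ge\operatorname{Re}\zeta+\frac12(\operatorname{Im}\zeta)^2$, which can be written as
\[
 |\zeta|-|\zeta|^2\ge\operatorname{Re}\zeta-\tfrac34|\zeta|^2-\tfrac14\operatorname{Re}\zeta^2 .
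\]
Take $\zeta=\hat\nu(\chi)$ and integrate against $\m$. This gives
\begin{align*}
 s^2&\ge\E\big[k(a)-\tfrac34k(a-b)-\tfrac14k(a+b)\big]\\
 &=\frac sR\,\E\big[\tfrac34N(a-b)+\tfrac14N(a+b)-N(a)\big]+O(s^2).
\end{align*}
By Lemma~\ref{lem:local}, the last bracket is at least
$\int(1_{\{p_a\ne p_b\}}+\frac14p_ap_b-p_a)\,dw-O(1)$. With $\beta(w)=\E\,p_a(w)$, we
conclude that
\begin{equation}\label{eq:beta}
 \int\beta\big(1-\tfrac74\beta\big)\,dw\le O(sR+1).
\end{equation}
For $0\le\beta\le1$ one has
\begin{equation}\label{eq:elem}
 \beta(1-\beta)\le8\beta\big(1-\tfrac74\beta\big)+85\big(\beta-\tfrac12\big)_+^2 .
\end{equation}
This is clear when $\beta\le7/13$. For larger $\beta=\frac12+y$ it follows from
$85y^2-13y+\frac12>0$.

Let $u_*=\E\,u_a$ and $\sigma^2=\E\norm{u_a-u_*}^2=\int\beta(1-\beta)$. The choice of $o$
gives $(\beta-\frac12)_+\le|u_*-\bar u|$, and we have $\norm{u_*-\bar u}^2\le R-\sigma^2$.
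So \eqref{eq:beta} and \eqref{eq:elem} yield
\[
 \sigma^2\le85(R-\sigma^2)+O(sR+1).
\]
For $s$ small this implies $\sigma^2\le0.99R$. The set where
$\norm{u_a-u_*}^2\le0.995R$ therefore has $\nu$-measure $\gtrsim1$, and so it is rich.
\end{proof}

We can now reach a contradiction. Let $K$ and $\nu$ belong to $S$. Let $R$ be the least
radius of a closed $d$-ball that is centered in $S$ and has $\nu$-measure at least $1/2$.
After passing to a subsequence, either $R\to\infty$ or $R$ is bounded.

\subsection{The case of large height}
Suppose that $R\to\infty$. Draw $a_0,a_1,a_2$ independently from $\nu$. Let $l_i$ be the
measure of the set where $u_{a_i}$ differs from both of the other two functions, so that
$d(a_i,a_j)=l_i+l_j$. By the choice of $R$, with probability at least $1/8$ we have
$l_0+l_1\le2R$ and $l_0+l_2\ge R$. In that event either $l_2\ge R/2$, or else $l_0\ge R/2$
and $l_1+l_2\le3R$. By symmetry,
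\[
 \mathbb P\{l_2\ge R/2,\ l_0+l_1\le3R\}\ge1/16 .
\]
Fix $a_0$ for which the conditional probability is at least $1/16$. Use the orientation
$o=u_{a_0}$ and the intensity $t=1/R$. By Lemma~\ref{lem:local}(a),
\[
 N(a_1)=l_0+l_1+O(1),\qquad\int k_w(a_1)(1-k_w(a_2))\,dw=l_2+O(1).
\]
Hence \eqref{eq:poisson} shows that $y_W=\int k_W\,d\nu$ satisfies
$\E\,y_W(1-y_W)\gtrsim1$. So with probability $\gtrsim1$, Lemma~\ref{lem:coinc} applies to
$k_W$ with an absolute $\delta$. Averaging its conclusion by means of \eqref{eq:poisson}, we
obtain
\[
 \sum_{a,b}K(a,b)\,e^{-N(a-b)/R}\big(1-e^{-I(a,b)/R}\big)\gtrsim1,\qquad
 I(a,b):=\int k_w(a-b)(1-k_w(b))\,dw .
\]
By Lemma~\ref{lem:rich}(b), there are a point $b$ and a rich set $B$ such that
\[
 N(a-b)\lsm R\quad\text{and}\quad I(a,b)\gtrsim R\qquad\text{for all }a\in B.
\]

Put $R'=N(b)$. Since $I(a,b)\le R'\le I(a,b)+N(a-b)$, we have $R'\gtrsim R$, and there is a
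constant $c_0>0$ with $I(a,b)\ge c_0R'$ on $B$. Lemma~\ref{lem:local}(b) gives
$d(a,b)\le N(a-b)+O(1)$, so $B$ has diameter $O(R')$. By Proposition~\ref{prop:shrink}, $B$
has a rich subset $B'$ of diameter at most $c_0^2R'/4$.

We continue to use the orientation $u_{a_0}$. For $a\in B'$, the functions
$w\mapsto k_w(a-b)$ take values in $[0,1]$. Each has mean at least $c_0$ for the probability
measure $(1-k_w(b))\,dw/R'$. Since $\#B'\to\infty$, Cauchy--Schwarz gives distinct
$a,a'\in B'$ with
\[
 \int k_w(a-b)\,k_w(a'-b)\,(1-k_w(b))\,dw\ge c_0^2R'/2 .
\]
By \eqref{eq:gap}, the left side is at most $c_0^2R'/4+O(1)$. This is impossible, because
$R'\to\infty$.

\subsection{The case of bounded height}
Suppose that $R$ is bounded, and allow implicit constants to depend on its bound. By
Lemma~\ref{lem:rich}(a), some ball $B$ of radius $R$ is rich. Let $a_0$ be its center, and
consider the additive map $y(\xi)=\xi_1/z_{a_0}$ on $\Gamma$. For distinct $a,b\in B$, the
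number $y(a-b)$ is nonzero and has height $O(1)$. If $\iota$ is a uniformly random embedding
of $\mathbb K$ in $\C$, it follows that
\begin{equation}\label{eq:arch}
 \E\,\big|\log|\iota y(a-b)|\big|\le2\hgt(y(a-b))\lsm1 .
\end{equation}
Let $\zeta$ be an independent complex Gaussian, normalized by
$\E\,e^{i\operatorname{Re}(\zeta z)}=e^{-|z|^2}$. For a large fixed integer $J$, define
random characters
\[
 \chi_j(\xi)=\exp\big(i\,2^j\operatorname{Re}(\zeta\,\iota y(\xi))\big),\qquad-J\le j\le J .
\]
Let $\m$ be the law of $\chi_j$ when $j$ is also chosen uniformly.

Let $\nu$ now be the extremal measure of any rich subset of $B$, and put
\[
 t_j=1-|\hat\nu(\chi_j)|^2=\sum_{a,b}\nu(a)\nu(b)\big(1-\operatorname{Re}\chi_j(a-b)\big).
\]
Since $\chi_{j+1}=\chi_j^2$, we have $t_{j+1}\le4t_j$. For $a\ne b$, \eqref{eq:arch} shows
that $2^{-J/2}\le|\iota y(a-b)|\le2^{J/2}$ with probability $1-O(1/J)$. The terms with $a=b$
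have total weight $o(1)$ by Lemma~\ref{lem:rich}(a). Therefore
\[
 \E\,t_{-J}\lsm1/J,\qquad\E(1-t_J)\lsm1/J+o(1).
\]
For $J$ large, independently of $\nu$, we thus have $t_{-J}<1/8\le t_J$ with probability at
least $1/2$. In that event some $t_j$ lies in $[1/8,1/2]$, and for this $j$ we have
$|\hat\nu(\chi_j)|(1-|\hat\nu(\chi_j)|)\ge1/20$. Hence every rich subset of $B$ satisfies
\[
 \int|\hat\nu|\,(1-|\hat\nu|)\,d\m\ge\frac1{40(2J+1)} .
\]
This contradicts Proposition~\ref{prop:stable}.

Both cases are impossible. This proves Proposition~\ref{prop:gain}, and with it
Theorem~\ref{thm:main}.\qed

\end{document}
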